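\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\CG}{\mathcal G}
\newcommand{\CS}{\mathcal S}
\newcommand{\CN}{\mathcal N}
\newcommand{\bA}{\mathbf A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dimB}{\overline{\dim}_B}
\newcommand{\Proof}{\noindent\textit{Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\Step}[1]{\smallskip\noindent\textit{Step #1.}}

\title{\bf Removable boundary sets and Fatou sets\\ for $p$-harmonic equations with absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract} We consider solutions of $-\Delta_pu+|u|^{q-1}u=0$ in a bounded $C^2$ domain of $\R^N$ which vanish on the boundary outside an arbitrary compact set $K$. For every $p>1$ we express the critical exponent for the removability of $K$ through the growth of $p$-subharmonic functions. For every $p\ne2$ and every supercritical $q$ we construct a removable set and a non-removable set of smaller dimension. Hence, in contrast with the case $p=2$, no Bessel capacity characterizes removability. For large $q$ a removable set can occupy all of the boundary except an arbitrarily small area. We also construct, for $p\neq2$, bounded $p$-harmonic functions whose Fatou set has Hausdorff dimension less than $N-1$.}

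\section{Introduction}

Let $\Om\subset\R^N$ ($N\ge2$) be a bounded domain of class $C^2$, let $q>p-1>0$, and let $K$ be a nonempty compact proper subset of $\partial\Om$. We write $\Delta_pu=\operatorname{div}(|Du|^{p-2}Du)$ and consider the equation
\begin{equation}\label{eq}
-\Delta_pu+|u|^{q-1}u=0 .
\end{equation}
The set $K$ is called \emph{removable} if $u=0$ is the only solution of \eqref{eq} in $\Om$ which belongs to $C(\overline\Om\setminus K)$ and vanishes on $\partial\Om\setminus K$. The problem is to decide which sets are removable.

For $p=2$ the answer is known. Gmira and V\'eron \cite{GV} proved that a point is removable exactly when $q\ge(N+1)/(N-1)$. By the work of Le Gall \cite{LG}, Dynkin and Kuznetsov \cite{DK}, and Marcus and V\'eron \cite{MV1,MV2}, a general $K$ is removable exactly when its Bessel capacity $C_{2/q,q'}$ on $\partial\Om$ is zero. The theory of boundary traces in the supercritical range is built on this criterion.

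For $p\neq2$ the results we know of concern isolated singularities; see \cite{BV} and the book \cite{Ve}. Two exponents compete. One is the scaling exponent
$$\beta_q=\frac p{q+1-p}.$$
The other is the number $\beta_*=\beta_*(N,p)>0$ for which the half-space $H=\{x_N>0\}$ carries a positive $p$-harmonic function $V$, homogeneous of degree $-\beta_*$ and vanishing on $\partial H\setminus\{0\}$ (see \cite{PV}). They coincide when $q=q_c:=p-1+p/\beta_*$. For $p=N$ one has $\beta_*=1$ and $q_c=2N-1$. In that case Borghol and V\'eron \cite{BV} showed that a point is removable exactly when $q\ge q_c$, and classified the positive singular solutions for $q<q_c$. Their results have the same form as the semilinear ones, but they point out that no trace theory is available for the quasilinear equation.

We treat arbitrary compact sets and all $p>1$. Put $d_K(x)=\dist(x,K)$. Let $\CS(K,\Om)$ be the set of functions $w\in C(\overline\Om\setminus K)$, $w\ge0$, $w\not\equiv0$, which are $p$-subharmonic in $\Om$ and vanish on $\partial\Om\setminus K$. Define
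\begin{equation}\label{betaK}
\beta(K)=\inf\Big\{\beta>0:\ \sup_\Om d_K^{\,\beta}\,w<\infty\ \text{ for some }w\in\CS(K,\Om)\Big\}.
\end{equation}
This number does not involve the absorption term, yet it determines the critical exponent of $K$.\medskip

\noindent{\bf Theorem A} {\it Let $p>1$. The set $K$ is removable if $\beta_q<\beta(K)$, and it is not removable if $\beta_q>\beta(K)$.}\medskip

We denote by $\dim$ the Hausdorff dimension and by $\dimB$ the upper box dimension, so that $\dim\le\dimB$. For $p=2$, Theorem A and the capacity criterion give $\beta(K)=N-1-\dim K$. The dimension which separates removable from non-removable sets is then
\begin{equation}\label{dq}
d_q=(N-1)\Big(1-\frac{\beta_q}{\beta_*}\Big).
\end{equation}
Our main result is that for $p\ne2$ there is no separating dimension, whatever the supercritical exponent.\medskip

\noindent{\bf Theorem B} {\it Let $p\ne2$. There is $a=a(N,p)\in(0,1)$ with the following properties.\smallskip

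\noindent(i) For every $q>q_c$ there are compact sets $K_1,K_2\subset\partial\Om$ such that $K_1$ is not removable, $K_2$ is removable, and $\dimB K_1<d_q<\dim K_2$. Consequently the removable sets are not the compact null sets of any Bessel capacity, nor of the Hausdorff measure associated with any gauge function.\smallskip

\noindent(ii) For every $\eps>0$ there is a compact set $K\subset\partial\Om$, with $\partial\Om\setminus K$ of area less than $\eps$, which is removable for all $q>p-1+p/a$.\smallskip

\noindent(iii) There is a compact set $K\subset\partial\Om$ with $\dimB K\le N-1-a$ which is not removable for any $q$.}\medskip

Both (ii) and (iii) are false for $p=2$. The source of the difference is the phenomenon discovered by Wolff \cite{Wo} for $p>2$, and extended by Lewis \cite{Le} to $1<p<2$: a periodic $p$-harmonic function in a half-plane need not tend at infinity to the mean of its boundary values. Using lacunary series, Wolff deduced that the \emph{Fatou set} of a bounded $p$-harmonic function, that is, the set of boundary points at which it has a limit along the normal, can have measure zero. Llorente, Manfredi and Wu \cite{LMW} deduced that $p$-harmonic measure is not additive on null sets. Akman, Lewis and Vogel \cite{ALV} obtained such results in the disc.

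In the other direction, the dimension of the Fatou set is bounded below by a positive constant \cite{MW,FGMS}. To our knowledge it has remained open whether it can be less than $N-1$, even in the plane (see \cite[Section 8]{Va}). This was conjectured in \cite{LMW}, by analogy with the results of \cite{KLW} on trees. The estimate behind Theorem B settles the question.\medskip

\noindent{\bf Theorem C} {\it Let $p\neq2$. There is a bounded $p$-harmonic function in $\Om$ whose Fatou set has Hausdorff dimension at most $N-1-a/3$. For every $q>p-1$ there is a bounded nonnegative solution of \eqref{eq} with the same property.}\medskip

The periodic function and the idea of superposing its dilates are Wolff's. His construction uses very rapidly increasing frequencies and yields statements about Lebesgue measure. Dimensions and critical exponents require power rates. We obtain them in Proposition \ref{product}, an exponential moment bound for series whose frequencies form a geometric progression. Theorem A rests on a comparison principle in thin sets, which we apply between consecutive level sets of $w$.\medskip

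The sections are:\smallskip

\noindent 1- Introduction

\noindent 2- The critical exponent of a compact set

\noindent 3- Lacunary boundary data

\noindent 4- Removable and non-removable sets

\noindent 5- The dimension of the Fatou set

\section{The critical exponent of a compact set}

We set $n=N-1$, $x=(x',x_N)$, $\rho(x)=\dist(x,\partial\Om)$ and $\bA(\xi)=|\xi|^{p-2}\xi$. The letters $c,C$ stand for positive constants which may vary from line to line. Sub- and supersolutions, in particular $p$-subharmonic and $p$-superharmonic functions, are continuous and belong to $W^{1,p}_{loc}$. We use the following classical facts, for $\Delta_pu=0$ and for \eqref{eq}; see \cite{HKM,MZ,To,VV}.\smallskip

\noindent(F1) The comparison principle holds in bounded open sets. The maximum of two subsolutions is a subsolution. A nonnegative subsolution which tends to $0$ on a relatively open part of the boundary remains a subsolution when extended by $0$ across that part.\smallskip

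\noindent(F2) The Dirichlet problem with continuous data is solvable in bounded open sets with the exterior cone property. A bounded family of solutions is locally bounded in $C^{1,\alpha}$. It is equicontinuous up to any part of the boundary where the data are equicontinuous and the cone property is uniform.\smallskip

\noindent(F3) Positive $p$-harmonic functions satisfy Harnack's inequality, and $p$-subharmonic functions satisfy the strong maximum principle. By the weak Harnack inequality there is $c_0=c_0(N,p)\in(0,1)$ with this property: if $w$ is $p$-subharmonic in $\{r<|x-z|<3r\}$, $0\le w\le m$, and $w=0$ where $x_N-z_N<-|x'-z'|$, then $w\le(1-c_0)m$ on $\{|x-z|=2r\}$.\smallskip

\noindent(F4) A nonnegative subsolution of \eqref{eq} in $B(x,r)$ satisfies $u(x)\le C(N,p,q)\,r^{-\beta_q}$.\medskip

In a set of width $r$ along the boundary, the natural size of a right-hand side is $r^{-p}$. We first show that one of size $r^{-\sigma}$ with $\sigma<p$ has a small effect, however rough the set and the boundary values are.

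\begin{proposition}\label{thin}
Let $0<\sigma<p$ and $0<\eps<1$. There is $\tau_0=\tau_0(\Om,p,\sigma,\eps)>0$ with the following property. Let $r>0$, let $D\subset\{x\in\Om:\rho(x)<r\}$ be open, and let $h:D\to[0,1]$ be $p$-subharmonic. Let $u\in C(D)\cap W^{1,p}_{loc}(D)$ be nonnegative and satisfy $\Delta_pu\le\tau_0r^{-\sigma}$ in $\{u<1\}$. If $\limsup(h-u)\le0$ at every point of $\partial D$, then $h\le u+\eps$ in $D$.
\end{proposition}

\Proof Put $\chi(t)=t-\frac\eps2t(1-t)$ and $\tilde h=\chi(h)$. Then $h-\eps/2\le\tilde h\le h$, and on $[0,1]$ we have $\frac12\le\chi'\le\frac32$ and $\chi''=\eps$. Multiplying test functions by $\chi'(h)^{p-1}$, we find that
$$\Delta_p\tilde h\ge c\,|D\tilde h|^p\quad\text{weakly in }D,\qquad c=c(p,\eps)>0.$$
For $t>0$ the function $\zeta=(\tilde h-u-t)_+$ has compact support in $D\cap\{u<1\}$, and $\zeta\le1$. Testing both inequalities with $\zeta$ gives
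$$\int\big(\bA(D\tilde h)-\bA(Du)\big)\cdot D\zeta+c\int\zeta\,|D\tilde h|^p\le\tau_0r^{-\sigma}\mu(t),\qquad\mu(t):=|\{\tilde h-u>t\}|.$$
For all $\xi,\xi'\in\R^N$,
$$|\xi-\xi'|^p\le C\big[(\bA(\xi)-\bA(\xi'))\cdot(\xi-\xi')+|\xi|^p\big],$$
because the bracket is continuous, homogeneous of degree $p$, and positive unless $\xi=\xi'=0$. Since $\zeta\le1$, the function $y=\zeta^{1+1/p}\in W^{1,p}_0(\Om)$ therefore satisfies
\begin{equation}\label{energy}
\|Dy\|_p^p\le C\tau_0r^{-\sigma}\mu(t).
\end{equation}
Hardy's inequality gives $\|y\|_p\le Cr\|Dy\|_p$, and Sobolev's inequality gives $\|y\|_{pN/n}\le C\|Dy\|_p$. Interpolating with weights $\sigma/p$ and $1-\sigma/p$, we find $p_1=p_1(N,p,\sigma)>p$ such that $\|y\|_{p_1}^p\le Cr^\sigma\|Dy\|_p^p$. Together with \eqref{energy} this yields
$$(t'-t)^{p+1}\mu(t')^{p/p_1}\le C\tau_0\,\mu(t)\qquad\text{for }t'>t>0,$$
with $C$ independent of $r$ and $D$. Since $p_1>p$ and $\mu\le|\Om|$, Stampacchia's iteration lemma shows that $\mu(t)=0$ for $t>C\tau_0^{1/(p+1)}$. It remains to choose $\tau_0$ so that this number is less than $\eps/2$.\qed

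\begin{theorem}\label{critical}
If $\beta_q<\beta(K)$, then $K$ is removable. If $\beta_q>\beta(K)$, then $K$ is not removable.
\end{theorem}

\Proof Suppose that a solution $u\not\equiv0$ vanishes on $\partial\Om\setminus K$. We may assume that $u_+\not\equiv0$, so that $u_+\in\CS(K,\Om)$. As in \cite[Proposition 2.1]{BV}, we extend $u_+$ by $0$ to a subsolution in $\R^N\setminus K$, and (F4) gives $u_+\le Cd_K^{-\beta_q}$. Thus $\beta(K)\le\beta_q$, which proves the first assertion.

Now let $\beta(K)<\beta_q$. Choose $\beta<\beta_q$, $w\in\CS(K,\Om)$ and $x_0\in\Om$ with $w\le C_wd_K^{-\beta}$ and $w(x_0)=1$. Choose $\gamma>1$ such that
$$\sigma:=\gamma\beta(q+1-p)<p,$$
and define $R>1$ by $R^{\gamma-1}=4$.

\Step1 Approximate solutions. Let $O_k$ be a finite union of closed balls of radius $1/k$, centred on $K$, whose interiors cover $K$. The set $\Om_k=\Om\setminus O_k$ has the exterior cone property, it contains $x_0$ for large $k$, and $w\in C(\overline{\Om_k})$. Let $u_k\geq0$ solve \eqref{eq} in $\Om_k$ with boundary values $w^\gamma$.

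\Step2 A uniform lower bound. We claim that for some $\tau\in(0,(2R)^{-\gamma}]$ independent of $k$,
\begin{equation}\label{bands}
u_k\ge A_j:=\tau R^{j\gamma}\quad\text{in }\Om_k\cap\{w\ge R^j\},\qquad j=0,1,2,\dots
\end{equation}
For large $j$ the set is empty, so we argue by downward induction. Assume \eqref{bands} for $j+1$ and put
$$D=\Om_k\cap\{R^j/2<w<R^{j+1}\},\qquad h=\frac{w-R^j/2}{R^{j+1}},\qquad u=\frac{u_k}{A_{j+1}}.$$
Then $0\le h\le1$ on $\overline D$. At a point of $\partial D\cap\Om_k$, either $h=0$, or $w=R^{j+1}$ and $u\ge1$. At a point of $\partial D\cap\partial\Om_k$ we have $u_k\ge(R^j/2)^\gamma\ge A_{j+1}$. Hence $h\le u$ on $\partial D$.

In $D$ we have $\rho\le d_K<r:=(2C_w)^{1/\beta}R^{-j/\beta}$. In $D\cap\{u<1\}$,
$$\Delta_pu=A_{j+1}^{q+1-p}u^q\le A_{j+1}^{q+1-p}=C\tau^{q+1-p}r^{-\sigma},$$
where $C$ is independent of $j$, $k$ and $\tau$, by the choice of $\sigma$. If $\tau$ is small, Proposition \ref{thin} applies with $\eps=1/(4R)$. At the points of $D$ where $w\ge R^j$ we have $h\ge1/(2R)$, and therefore $u_k\ge A_{j+1}/(4R)=A_j$. This proves \eqref{bands}. In particular $u_k(x_0)\ge\tau$.

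\Step3 Passage to the limit. By (F1) and (F4), $u_k\le C(d_K-1/k)^{-\beta_q}$ where $d_K>1/k$. By (F2) a subsequence converges locally uniformly in $\overline\Om\setminus K$. The limit solves \eqref{eq}, vanishes on $\partial\Om\setminus K$, and is at least $\tau$ at $x_0$.\qed

\section{Lacunary boundary data}

For $0<\eta\le1$ let $\CG_\eta$ be the family of domains $G=\{x_N>g(x')\}$, where $g:\R^n\to\R$ has Lipschitz constant at most $\eta$. This family is invariant under translations and dilations. By exhaustion and (F2), every bounded continuous function on $\partial G$ has a $p$-harmonic extension in $C(\overline G)$ with the same bounds.

We need one barrier. Let $\eta_1\le1/4$ and $l(x)=x_N+2\eta_1|x|$. In the cone $\{x_N>-\eta_1|x|\}$ we have $\eta_1|x|\le l\le2|x|$, $\frac12\le|Dl|\le\frac32$ and $|\Delta_pl|\le C\eta_1/|x|$. Hence
$$\Delta_p\sqrt l=(2\sqrt l)^{1-p}\Big(\Delta_pl-\frac{p-1}{2l}|Dl|^p\Big)\le0$$
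there, once $\eta_1=\eta_1(N,p)$ is fixed small enough. Comparison with multiples of $\sqrt{l(x-z)}$ gives two estimates for $G\in\CG_{\eta_1}$ and $z\in\partial G$, with $C_1=\eta_1^{-1/2}\sqrt2$. If $u\in C(\overline G)$ is $p$-subharmonic and bounded above, $A\in\R$ and $B\ge0$, then
\begin{equation}\label{global}
u\le A+B|x-z|^{1/2}\ \text{ on }\partial G\quad\Longrightarrow\quad u\le A+C_1B|x-z|^{1/2}\ \text{ in }G.
\end{equation}
If $w$ is $p$-subharmonic in $G\cap B(z,d)$, $0\le w\le m$, and $w$ vanishes on $\partial G\cap B(z,d)$, then
\begin{equation}\label{local}
w(x)\le C_1m\,(|x-z|/d)^{1/2}.
\end{equation}

The periodic problem in the half-plane is studied in \cite{Wo}. We need its solution to be unique among all bounded solutions, periodic or not.

\begin{proposition}\label{cell}
Let $\phi:\R\to\R$ be Lipschitz and $1$-periodic. There is exactly one bounded $p$-harmonic function $U_\phi\in C(\overline H)$ with $U_\phi(x',0)=\phi(x_1)$. It depends only on $(x_1,x_N)$, and it converges uniformly to a constant $\mm(\phi)$ as $x_N\to\infty$.
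\end{proposition}

\Proof Let $u$ be such a function, with $|u|\le\Gamma$. For $T\ge1$ let $u_T^\pm$ minimize the $p$-energy on $(\R^n/\Z^n)\times(0,T)$, with values $\phi(x_1)$ at $x_N=0$ and $\pm\Gamma$ at $x_N=T$. The translates of $u$ by $\Z^n$ are equicontinuous, so their supremum is a periodic $p$-subharmonic function with boundary values $\phi(x_1)$. Comparison on the cylinder gives $u\le u_T^+$. In the same way $u\ge u_T^-$.

The energies of $u_T^\pm$ are bounded independently of $T$, as one sees from a competitor which is constant for $x_N\ge1$. Testing with $u_T^+-u_T^--2\Gamma x_N/T$ and using H\"older's inequality, we get
$$\int\big(\bA(Du_T^+)-\bA(Du_T^-)\big)\cdot D(u_T^+-u_T^-)\le\frac CT\int\big(|Du_T^+|^{p-1}+|Du_T^-|^{p-1}\big)\le CT^{1/p-1}.$$
As the energies are bounded, it follows that $\|D(u_T^+-u_T^-)\|_p\to0$. Hence $u_T^+-u_T^-\to0$ in $L^p_{loc}$, and there is at most one solution bounded by $\Gamma$.

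By uniqueness $U_\phi$ depends only on $(x_1,x_N)$ and is periodic in $x_1$. By the interior gradient estimate its oscillation on $\{x_N=t\}$ is at most $C/t$. By \eqref{global} with $B=0$, the same bound holds on $\{x_N\ge t\}$.\qed

The functional $\mm$ is nondecreasing, and $\mm(s\phi+t)=s\,\mm(\phi)+t$ for all real $s,t$. \emph{From now on $p\ne2$.} This assumption enters only through the following result.\medskip

\noindent{\bf Theorem} (Wolff \cite[Lemma 1]{Wo} for $p>2$, Lewis \cite{Le} for $1<p<2$) {\it There is a Lipschitz $1$-periodic function $\phi$ such that $\mm(\phi)\ne\int_0^1\phi$.}\medskip

Changing the sign of $\phi$ if necessary and adding a constant, we get $\mm(\phi)<0<\int_0^1\phi$. For small $t>0$ we then have $\mm(e^{t\phi})\le1+t\,\mm(\phi)+Ct^2<1$. So we can fix, once and for all, $\phi$ and $\theta$ such that
\begin{equation}\label{phi}
\int_0^1\phi>0,\qquad\mm(e^\phi)<\theta<1.
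\end{equation}
In the rest of this section all constants depend only on $N$ and $p$.

\begin{proposition}\label{onestep}
There are $L\ge1$, $\delta\in(0,1)$ and $\eta_0\in(0,\eta_1]$ with the following property. Let $G\in\CG_{\eta_0}$, $z\in\partial G$, and let $u\in C(\overline G)$ be $p$-subharmonic and bounded above. If $u\le e^{\phi(x_1)}+\delta|x-z|^{1/2}$ on $\partial G$, then $u(z+Le_N)\le\theta$.
\end{proposition}

\Proof Choose $L$ so that $U_{e^\phi}<\theta$ on $\{x_N=L\}$. Suppose that there are counterexamples $u_i$ in domains $G_i$, with $\delta_i\to0$ and Lipschitz constants tending to $0$. After a translation, $z_i=0$ and the periodic term is $\varphi_i(x)=e^{\phi(x_1+s_i)}$, where we may assume that $s_i\to s$.

Put $R_i=1/\delta_i$ and $\Gamma=\max e^\phi+C_1$. By \eqref{global}, $u_i\le\Gamma$ in $G_i\cap B(0,R_i)$. Let $v_i$ be $p$-harmonic in this set, with continuous boundary values which lie between $\varphi_i$ and $\Gamma$, equal $\varphi_i$ for $|x|\le R_i/2$, and equal $\Gamma$ for $|x|=R_i$. Then $u_i\le v_i+\delta_i^{1/2}$. By (F2) and Proposition \ref{cell}, a subsequence of $v_i$ converges locally uniformly in $H$ to $U_{e^\phi}(\cdot+se_1)$. This contradicts $u_i(Le_N)>\theta$.\qed

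For an integer $M\geq2$ put
$$S_k(s)=\sum_{j=0}^{k-1}\phi(M^js),\qquad f_k=e^{S_k},\qquad f_0=1 .$$
We fix $M$ so large that the following two properties hold.

The first is that, with $\delta'=\delta e^{-\|\phi\|_\infty}$,
\begin{equation}\label{slow}
f_k(s)\le f_k(t)\Big(1+\delta'\big(M^k|s-t|\big)^{1/2}\Big)\qquad\text{for all }k\ge0\text{ and }s,t\in\R.
\end{equation}
Indeed, with $y=M^k|s-t|$ we have $|S_k(s)-S_k(t)|\le C\sum_{i\ge1}\min(1,M^{-i}y)$, where $C$ depends only on $\phi$. If $y\le M$, this gives $f_k(s)/f_k(t)\le1+C'y/M\le1+C'M^{-1/2}y^{1/2}$. If $y\ge M$ and $\log M\ge4C$, it gives $f_k(s)/f_k(t)\le e^{2C}y^{C/\log M}\le e^{2C}M^{-1/4}y^{1/2}$.

The second is that the numbers $\phi_d=\min_{[d/M,(d+1)/M]}\phi$, $0\le d<M$, have a positive sum. This is possible by \eqref{phi}. Then $\sum_de^{-t\phi_d}<M$ for some small $t>0$, and we fix $a\in(0,1)$ such that
\begin{equation}\label{a}
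\sum_de^{-t\phi_d}\le M^{1-a},\qquad\theta\le M^{-a}.
\end{equation}
If $s\in[0,1)$ has $M$-adic digits $d_1,d_2,\dots$, then $S_k(s)\ge\phi_{d_1}+\dots+\phi_{d_k}$. At most $(\sum_de^{-t\phi_d})^k$ words of length $k$ make this sum nonpositive. Therefore
\begin{equation}\label{count}
\{s\in[0,1):S_k(s)\le0\}\ \text{ is covered by at most $M^{(1-a)k}$ intervals of length $M^{-k}$.}
\end{equation}

Thus $f_k>1$ outside an exponentially small set. Nevertheless its $p$-harmonic extension is exponentially small away from the boundary.

\begin{proposition}\label{product}
Let $G\in\CG_{\eta_0}$, $z\in\partial G$, and let $u\in C(\overline G)$ be $p$-subharmonic and bounded above. Assume that
$$u\le\sum_{j=0}^kc_jf_j(x_1)+\eps|x'-z'|^{1/2}\quad\text{on }\partial G,$$
where $c_j\ge0$ and $\eps\ge0$. Then, with $C$ independent of $k$,
$$u\le C\sum_{j=0}^kc_j\theta^j+C\eps|x-z|^{1/2}\quad\text{in }G+2Le_N.$$
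\end{proposition}

\Proof Put $\psi(x)=\eps|x'-z'|^{1/2}$.

\Step1 We remove the highest frequency by moving the boundary upwards. Let $G'\subset G$ be a vertical translate of $G$, and suppose that
\begin{equation}\label{ind}
u\le\sum_{j=0}^{i+1}b_jf_j(x_1)+\psi+B\quad\text{on }\partial G',
\end{equation}
with $b_j\geq0$. Fix $\xi\in\partial G'$ and write $y=M^i|x-\xi|$. By \eqref{slow},
\begin{align*}
f_j(x_1)&\le f_j(\xi_1)\big(1+\delta M^{(j-i)/2}y^{1/2}\big)\qquad(j\le i),\\
f_{i+1}(x_1)&=f_i(x_1)e^{\phi(M^ix_1)}\le f_i(\xi_1)\big(e^{\phi(M^ix_1)}+\delta y^{1/2}\big).
\end{align*}
Moreover $\psi(x)\le\psi(\xi)+\eps M^{-i/2}y^{1/2}$. Hence $u\le P+Q\big(e^{\phi(M^ix_1)}+\delta y^{1/2}\big)$ on $\partial G'$, where
\begin{align*}
P&=\sum_{j\le i}b_jf_j(\xi_1)+\psi(\xi)+B,\\
Q&=b_{i+1}f_i(\xi_1)+\sum_{j\le i}M^{(j-i)/2}b_jf_j(\xi_1)+\eps\delta^{-1}M^{-i/2}.
\end{align*}
We apply Proposition \ref{onestep} to $(u(M^{-i}\cdot)-P)/Q$ in $M^iG'$, or \eqref{global} if $Q=0$, and get
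$$u(\xi+LM^{-i}e_N)\le P+\theta Q.$$
Since $\xi$ is arbitrary, an inequality of the form \eqref{ind} holds on $\partial G'+LM^{-i}e_N$. The sum now ends at $j=i$, and the new constants are
$$b_i'=2b_i+\theta b_{i+1},\qquad b_j'=(1+M^{(j-i)/2})\,b_j\quad(j<i),\qquad B'=B+\eps\delta^{-1}M^{-i/2}.$$

\Step2 We start from $b_j=c_j$, $B=0$, and apply Step 1 for $i=k-1,\dots,0$. Let $t_i$ be the coefficient of $f_i$ just after the step with index $i$, and let $t_k=c_k$. With $\Pi=\prod_{l\ge0}(1+M^{-l/2})<\infty$ we have $t_i\le\Pi c_i+\theta t_{i+1}$. Hence $t_0\le\Pi\sum_jc_j\theta^j$. The total displacement $h$ is at most $2L$, and
$$u\le t_0+C\eps+\psi\quad\text{on }\partial G+he_N.$$
We conclude by \eqref{global} at the point $z+he_N$, noting that $|x-z|\ge L\geq1$ in $G+2Le_N$.\qed

A first consequence is that a set of dimension $n-a$ can carry a bounded $p$-subharmonic function. For $z\in\partial G$ and $r>0$ we denote by $W(z,r)$ the closed ball of centre $z+re_N$ and radius $r/4$.

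\begin{proposition}\label{bump}
There are $\Lambda\ge2$ and $C$ with the following property. For $G\in\CG_{\eta_0}$, $z\in\partial G$ and $r>0$ there exist a nonempty compact set $F(z,r)\subset\partial G\cap B(z,\Lambda r)$ and a $p$-subharmonic function $b_{z,r}:G\to[0,1]$ such that\smallskip

\noindent(i) for $0<s\le r$, the set $F(z,r)$ is covered by at most $C(r/s)^{n-a}$ balls of radius $s$ centred on it;\smallskip

\noindent(ii) $b_{z,r}$ vanishes outside $B(z,\Lambda r)$ and tends to $0$ at every point of $\partial G\setminus F(z,r)$;\smallskip

\noindent(iii) $b_{z,r}\ge3/4$ on $W(z,r)$.
\end{proposition}

\Proof We may assume that $z=0$ and $r=4L$, so that $W(z,r)\subset G+2Le_N$. For $k\ge k_0$ let $v_k:\overline G\to[0,1]$ be a $p$-harmonic function with boundary values
$$\min\Big\{1,\ \sum_{j=k_0}^kf_j(x_1)+\eps|x'|^{1/2}\Big\}.$$
By Proposition \ref{product} we can fix $k_0$ and $\eps>0$ so that $v_k\le1/8$ on $W(z,r)$ for all $k$. A subsequence converges locally uniformly in $G$ to a $p$-harmonic function $v$. Put
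$$F=\{x\in\partial G:\ |x'|\le\eps^{-2}\ \text{ and }\ S_j(x_1)\le0\text{ for all }j\ge k_0\}.$$
This set is compact, and it satisfies (i) by \eqref{count}. Every point of $\partial G\setminus F$ has a neighbourhood in $\partial G$ on which $v_k=1$ for all large $k$. By (F2), $v$ tends to $1$ at such a point.

Thus $1-v$, extended by $0$, is $p$-subharmonic in $\R^N\setminus F$. By (F3), for $R\ge2\eps^{-2}$ its supremum on $\{|x|\ge2R\}$ is at most $1-c_0$ times its supremum on $\{|x|\ge R\}$. So $1-v\le1/8$ outside $B(0,\Lambda r)$ for a suitable $\Lambda$. The function $b_{z,r}=(7/8-v)_+$ satisfies (ii) and (iii). By the maximum principle, $F$ is not empty.\qed

\section{Removable and non-removable sets}

We first explain how to pass between $\Om$ and graph domains. Let $\nu$ be the inward unit normal to $\partial\Om$. For each $\eta$ there is $r_\eta>0$ such that, for every $z\in\partial\Om$ and in coordinates with $z=0$ and $e_N=\nu(z)$, the domain $\Om$ coincides in $B(0,r_\eta)$ with some $G\in\CG_\eta$. Dimensions and $\beta(K)$ are invariant under dilations. So once $\eta$ is chosen, we may dilate $\Om$ to make $r_\eta$ as large as we wish.

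For a compact set $K\subset\partial G$ we define $\CS(K,G)$ as before, with the additional requirement that $w$ has bounded support. A function of $\CS(K,G)$ supported in $B(0,r_\eta)$, with $K\subset B(0,r_\eta)$, extends by $0$ to a function of $\CS(K,\Om)$. Conversely, let $w\in\CS(K,\Om)$, let $O$ be a small open neighbourhood of $K$, and let $m=\max_{\overline\Om\setminus O}w$. The strong maximum principle gives $m<\sup w$. Hence
\begin{equation}\label{trunc}
(w-m)_+\in\CS(K,\Om),\qquad(w-m)_+=0\ \text{ outside }O .
\end{equation}
It follows that $\beta(K)$ can be computed in $G$ when $K\subset B(0,r_\eta)$. For $w\in\CS(K,G)$ we put
$$w^*(t)=\sup\{w(x):x\in G,\ d_K(x)\ge t\}.$$

The next two propositions force $w^*$ to grow. The first one concerns the closed periodic sets
$$E_{k_0}=\{s\in\R:S_k(s)\ge0\text{ for all }k\ge k_0\}.$$
By \eqref{count}, the measure of $E_{k_0}\cap[0,1]$ tends to $1$ as $k_0\to\infty$.

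\begin{proposition}\label{growth1}
Let $G\in\CG_{\eta_0}$, let $K\subset\partial G\cap\{x_1\in E_{k_0}\}$ be compact, and let $w\in\CS(K,G)$. Then there is $c>0$ such that $w^*(t)\ge c\,t^{-a}$ for all small $t$.
\end{proposition}

\Proof Since $w^*$ is monotone, it suffices to consider $t=M^{-k}$ with $k\geq k_0$ large. Let $\xi\in\partial G$, $d=d_K(\xi)$ and $x=\xi+2te_N$. We have $w(x)\le w^*(t)$, because $\dist(x,\partial G)\ge t$. If $d\ge8t$, then \eqref{local} in $B(\xi,d/2)$ gives $w(x)\le Cw^*(t)(t/d)^{1/2}$. If $z\in K$ is a point nearest to $\xi$, then \eqref{slow} gives
$$1\le f_k(z_1)\le f_k(\xi_1)\big(1+(d/t)^{1/2}\big).$$
Combining these estimates, we obtain $w\le Cw^*(t)f_k(x_1)$ on $\partial G+2te_N$.

Let $v$ be a bounded positive $p$-harmonic function in $G+2te_N$ with boundary values $f_k(x_1)$. Since $w$ has bounded support, $w\le Cw^*(t)v$ in that domain. Fix $x_0\in G$ with $w(x_0)>0$. For large $k$, Harnack's inequality, Proposition \ref{product} and \eqref{a} give
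$$v(x_0)\le Cv(x_0+2Le_N)\le C\theta^k\le Ct^a,$$
with $C$ independent of $k$. Hence $w(x_0)\le Cw^*(t)t^a$.\qed

The second one concerns sets made of well separated pieces. It uses the singular function $V$, normalized so that $V(x)\le|x|^{-\beta_*}$. In \cite{ALV} this function is used to estimate from below the extension of a periodic row of small bumps.

\begin{proposition}\label{growth2}
Let $0<\beta'<\beta_*$. There are $\eta$ and $C$, depending on $N,p,\beta'$, with the following property. Let $G\in\CG_\eta$, $w\in\CS(K,G)$ and $0<r\le s/2$. Assume that $K\subset\bigcup_{z\in Z}\overline B(z,r)$, where the points of $Z\subset\partial G$ are at mutual distance at least $s$. Then
$$w^*(2s)\le C(r/s)^{\beta'}w^*(r).$$
\end{proposition}

\Proof We discard the points of $Z$ whose distance to $K$ exceeds $r$, and put $\mu(t)=\sup\{w(x):\dist(x,Z)\ge t\}$. Then $\mu(2r)\le w^*(r)$ and $w^*(2s)\le\mu(s)$. For $2r\le t\le s/2$, the maximum principle shows that $\mu(t)$ is the maximum of $w$ on the spheres $|x-z|=t$, $z\in Z$.

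Let $T\ge4$ and $\eta=1/(2T)$, and suppose that $t\ge2r$ and $6Tt\le s$. For $z\in Z$, the set $G\cap\{t<|x-z|<2Tt\}$ lies in $\{x_N\ge z_N-t\}$. In this set the comparison principle gives
$$w(x)\le\mu(2Tt)+C\mu(t)\,V\Big(\frac{x-z}t+2e_N\Big),\qquad\text{where }\ \frac1C=\min_{\overline B(2e_N,1)}V .$$
Taking $|x-z|=Tt$, we get $\mu(Tt)\le\mu(2Tt)+CT^{-\beta_*}\mu(t)$. On the other hand, (F3) in the annuli $\{Tt<|x-z|<3Tt\}$ gives $\mu(2Tt)\le(1-c_0)\mu(Tt)$. Hence $\mu(Tt)\le C(N,p)\,T^{-\beta_*}\mu(t)$.

We fix $T$ so that $C(N,p)\,T^{-\beta_*}\le T^{-\beta'}$ and iterate from $t=2r$. This gives $\mu(s)\le C(r/s)^{\beta'}\mu(2r)$.\qed

We combine the two mechanisms by letting them act on complementary ranges of scales.

\begin{proposition}\label{large}
For $0<\alpha<1$ and $\eps>0$ there is a compact set $K\subset\partial\Om$ with
$$\dim K\ge n\alpha-\eps,\qquad\beta(K)\ge a\alpha+(1-\alpha)\beta_*-\eps .$$
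\end{proposition}

\Proof We may assume that $\eps<\min(\alpha,\beta_*)$. If the integers $l_j$ increase fast enough, the compact set
$$X=\{t\in[0,1]:\dist(t,l_j^{-1}\Z)\le l_j^{-1/\alpha}\text{ for all }j\}$$
has dimension $\alpha$ \cite[Example 4.7]{Fa}. By Frostman's lemma it carries a probability measure $\mu$ with $\mu(I)\le C|I|^{\alpha-\eps}$ for all intervals $I$. Take $E=E_{k_0}$ of positive measure. By Fubini's theorem $\int_0^1\mu(E-t)\,dt>0$. So for some $t_0\in[0,1]$ the set $X'=(X+t_0)\cap E$ has dimension at least $\alpha-\eps$.

Put $\beta'=\beta_*-\eps$, and take $\eta\le\eta_0$ for which Proposition \ref{growth2} holds. Let $G\in\CG_\eta$ coincide with the dilated $\Om$ in a large ball, and put
$$K=\{x\in\partial G:x'\in X'\times X^{n-1}\}.$$
The product inequality for Hausdorff dimension gives $\dim K\ge n\alpha-\eps$.

Let $w\in\CS(K,G)$ satisfy $w\le Cd_K^{-\beta}$. Put $s=1/l_j$ and $r=2\sqrt n\,s^{1/\alpha}$, and let $Z$ be the set of points of $\partial G$ above the lattice $t_0e_1+s\Z^n$. For large $j$, Propositions \ref{growth1} and \ref{growth2} give
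$$c\,s^{-a}\le w^*(2s)\le C(r/s)^{\beta'}r^{-\beta}.$$
Since $s$ is a constant multiple of $r^\alpha$, letting $j\to\infty$ we obtain $\beta\ge a\alpha+(1-\alpha)\beta'$.\qed

In the opposite direction we build $p$-subharmonic functions of slow growth on a Cantor set.

\begin{proposition}\label{small}
For $0<\alpha<1$ and $\eps>0$ there is a compact set $K\subset\partial\Om$ with
$$\dimB K\le(n-a)\alpha+\eps,\qquad\beta(K)\le(1-\alpha)\beta_*+\eps .$$
\end{proposition}

\Proof Let $c_1$ be the minimum of $V$ on $\{x_N\ge1/2,\ |x|\le2\}$, and define $\Lambda_1>2$ by $\Lambda_1^{-\beta_*}=c_1/2$. Let $\kappa>0$ be small, and put $s=\kappa^\alpha$ and $\eta=\min\{\eta_0,\kappa/(\Lambda_1s)\}$. Let $G\in\CG_\eta$ coincide with the dilated $\Om$ in $B(0,6\Lambda)$, with $0\in\partial G$. The constants $c,C$ below do not depend on $\kappa$.

\Step1 One generation. For $z\in\partial G$ and $r>0$, choose a set $Z(z,r)\subset F(z,r)$ of at most $Cs^{a-n}$ points such that the balls of radius $sr$ centred on it cover $F(z,r)$. Let $v_{z,r}$ be the continuous function which equals $1$ on the balls $W(\zeta,\kappa r)$, $\zeta\in Z(z,r)$, vanishes outside $G\cap B(z,3\Lambda r)$, and is $p$-harmonic elsewhere. It is $p$-superharmonic in $G\cap B(z,3\Lambda r)$, and it is $p$-subharmonic outside the balls $W(\zeta,\kappa r)$. We claim that
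\begin{equation}\label{gain}
v_{z,r}\ge c\,(\kappa/s)^{\beta_*}\quad\text{on }W(z,r).
\end{equation}

By scaling we take $r=1$, and we write $v=v_{z,1}$. Let $\zeta\in Z(z,1)$ and $y=\zeta+\kappa e_N$. By the choice of $\eta$, the half-annulus $\{x_N>y_N,\ \kappa/4<|x-y|<\Lambda_1s\}$ lies in $G\cap B(z,3\Lambda)$. In this half-annulus the comparison principle gives
$$v(x)\ge(\kappa/4)^{\beta_*}\big(V(x-y)-(\Lambda_1s)^{-\beta_*}\big).$$
If $x=\xi+se_N$ with $\xi\in\partial G$ and $|\xi-\zeta|\le s$, then $|x-y|\le2s$ and $x_N-y_N\ge s/2$, so that $V(x-y)\ge c_1s^{-\beta_*}$. Therefore $v\ge c(\kappa/s)^{\beta_*}$ on $F(z,1)+se_N$.

A second comparison, in $(G\cap B(z,\Lambda))+se_N$, gives $v\ge c(\kappa/s)^{\beta_*}b_{z,1}(\cdot-se_N)$. For $s\le1/4$ the last factor is at least $3/4$ at $z+e_N$. Harnack's inequality in $B(z+e_N,1/2)$ now yields \eqref{gain}.

\Step2 Iteration. With $c$ as in \eqref{gain}, define $A$ and $\beta$ by
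$$A=2c^{-1}(s/\kappa)^{\beta_*}=\kappa^{-\beta}.$$
Consider the sequences $(z_j)$ with $z_0=0$ and $z_{j+1}\in Z(z_j,\kappa^j)$. Let $Z_j$ be the finite set of possible values of $z_j$, and let $K$ be the compact set of limits of these sequences. Each of the sets $K$ and $Z_j$ lies within distance $2\Lambda\kappa^j$ of the other. Put
$$w=\sup\{A^jv_{z,\kappa^j}:\ j\ge0,\ z\in Z_j\}.$$
The terms of index $j$ vanish where $d_K>5\Lambda\kappa^j$. So the supremum involves locally finitely many terms in $\overline G\setminus K$. The function $w$ is continuous there, it vanishes on $\partial G\setminus K$ and outside $B(0,5\Lambda)$, and $w\le(5\Lambda)^\beta d_K^{-\beta}$.

A term $A^jv_{z,\kappa^j}$ can fail to be $p$-subharmonic near $x\in G$ only if $x\in W(\zeta,\kappa^{j+1})$ for some $\zeta\in Z_{j+1}$. In that case \eqref{gain} gives $w(x)\ge2A^j$, whereas the term is at most $A^j$. So this term can be omitted near $x$. Hence $w$ is locally the maximum of finitely many $p$-subharmonic functions, and $w\in\CS(K,G)$. We conclude that
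$$\beta(K)\le\beta,\qquad\dimB K\le\frac{\log(Cs^{a-n})}{\log(1/\kappa)}.$$
As $\kappa\to0$, the right-hand sides tend to $(1-\alpha)\beta_*$ and $(n-a)\alpha$.\qed

\begin{theorem}\label{main}
Let $p\neq2$ and let $a$ be given by \eqref{a}. Then assertions (i), (ii) and (iii) of Theorem B hold.
\end{theorem}

\Proof (i) Since $q>q_c$, the number $\alpha_q=1-\beta_q/\beta_*$ lies in $(0,1)$, and $d_q=n\alpha_q$. If $\alpha>\alpha_q$ is close to $\alpha_q$, then
$$(n-a)\alpha<d_q<n\alpha,\qquad(1-\alpha)\beta_*<\beta_q<a\alpha+(1-\alpha)\beta_* .$$
For small $\eps$, take $K_1$ from Proposition \ref{small} and $K_2$ from Proposition \ref{large}. Then $\dimB K_1<d_q<\dim K_2$ and $\beta(K_1)<\beta_q<\beta(K_2)$. By Theorem \ref{critical}, $K_2$ is removable and $K_1$ is not.

A Bessel capacity $C_{\gamma,s}$ on $\partial\Om$ vanishes on compact sets of dimension less than $n-\gamma s$, and is positive on those of larger dimension \cite[Section 5.1]{AH}. So if it is positive on $K_1$, it is positive on $K_2$. If the Hausdorff measure with gauge $h$ is positive on $K_1$, then $\dimB K_1<d_q$ forces $h(r)\ge r^{d_q}$ for all small $r$. That measure is then infinite on $K_2$. In neither case can the null sets be the removable sets.\smallskip

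(ii) Choose finitely many disjoint compact sets $P_i\subset\partial\Om$, each of diameter less than $r_{\eta_0}/2$, such that the area of $\partial\Om\setminus\bigcup_iP_i$ lies in $(0,\eps/2)$. In the coordinates attached to a point of $P_i$, put
$$K^i=\{x\in P_i:\ell x_1\in E_{k_0}\}.$$
By periodicity, the area of $K^i$ tends to $|E_{k_0}\cap[0,1]|$ times the area of $P_i$ as $\ell\to\infty$. So for suitable $k_0$ and $\ell$, the complement of $K=\bigcup_iK^i$ in $\partial\Om$ has area less than $\eps$.

Let $w\in\CS(K,\Om)$ satisfy $w\le Cd_K^{-\beta}$. Apply \eqref{trunc}, taking for $O$ a union of small neighbourhoods of the $K^i$ with disjoint closures. The restriction of $(w-m)_+$ to one of these neighbourhoods is not identically zero. It defines an element of $\CS(K^i,G)$, with $G\in\CG_{\eta_0}$, which is bounded by $Cd_{K^i}^{-\beta}$. After a dilation by $\ell$, Proposition \ref{growth1} gives $\beta\ge a$. Thus $\beta(K)\ge a$. By Theorem \ref{critical}, $K$ is removable whenever $\beta_q<a$, that is, whenever $q>p-1+p/a$.\smallskip

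(iii) Take $K=F(z,r)$ with $z\in\partial\Om$ and $r$ small. The bounded function $b_{z,r}$ belongs to $\CS(K,\Om)$, so $\beta(K)=0$, and Theorem \ref{critical} applies for every $q$.\qed

\section{The dimension of the Fatou set}

The Fatou set of a function $u$ in $\Om$ is the set of points $\xi\in\partial\Om$ for which $\lim_{t\to0^+}u(\xi+t\nu(\xi))$ exists. To prove Theorem C we place the sets of Proposition \ref{bump} at all scales, wherever there is room for them, and prescribe on them the values $1$ and $0$ alternately.

\begin{theorem}\label{fatou}
Let $p\ne2$, $q>p-1$ and $\lambda\in\{0,1\}$. There is a solution $u$ of $-\Delta_pu+\lambda u^q=0$ in $\Om$, with $0\le u\le1$, whose Fatou set has Hausdorff dimension at most $n-a/3$.
\end{theorem}

\Proof For $z\in\partial\Om$ and small $r$, Proposition \ref{bump} in the coordinates attached to $z$ provides a set $F(z,r)\subset\partial\Om$ and a function $b_{z,r}$ in $\Om$. The ball $W(z,r)$ has centre $z+r\nu(z)$. We fix $r_0$ so small that these objects are defined for $r\le r_0$, and that
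\begin{equation}\label{normal}
\xi+r\nu(\xi)\in W(z,r)\qquad\text{whenever }\xi,z\in\partial\Om,\ |\xi-z|\le r/8,\ r\le r_0 .
\end{equation}
We also require $\Lambda r_0\le\tau_0$, where $\tau_0$ is given by Proposition \ref{thin} with $\sigma=1$ and $\eps=1/8$. Put $r_j=r_0T^{-j}$, where $T\geq2$ will be chosen in Step 3. The constants $C$ do not depend on $T$.

\Step1 Construction of $u$. Let $Z_j$ be a maximal subset of $\partial\Om$ whose points are at mutual distance at least $r_j/8$. We define compact sets $F_j$ by induction. A point $z\in Z_j$ is called \emph{free} if $B(z,\Lambda r_j)$ does not meet $\bigcup_{i<j}F_i$, and $F_j$ is the union of the sets $F(z,r_j)$ over the free points $z\in Z_j$. The sets $F_j$ are pairwise disjoint.

Let $u_k$ be a solution with continuous boundary values in $[0,1]$ which, for $j\le k$, equal $1$ on $F_j$ if $j$ is even and $0$ on $F_j$ if $j$ is odd. Then $0\le u_k\le1$ and $0\le\Delta_pu_k\le1$. Let $z\in Z_j$ be free, with $j\le k$, and let $D=\Om\cap B(z,\Lambda r_j)$. If $j$ is odd, the comparison principle gives $u_k\le1-b_{z,r_j}$ in $D$. If $j$ is even, Proposition \ref{thin} gives $u_k\ge b_{z,r_j}-1/8$ in $D$. A subsequence of $u_k$ converges locally uniformly to a solution $u$, and for every free $z\in Z_j$,
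\begin{equation}\label{osc}
u\ge5/8\ \text{ on }W(z,r_j)\ \text{ if $j$ is even},\qquad u\le1/4\ \text{ on }W(z,r_j)\ \text{ if $j$ is odd}.
\end{equation}

\Step2 Location of the Fatou set. For $j\ge1$ put
$$X_j=\Big\{\xi\in\partial\Om:\dist\Big(\xi,\bigcup_{i<j}F_i\Big)\le2\Lambda r_j\Big\}.$$
If $\xi\in\partial\Om\setminus X_j$, a point of $Z_j$ nearest to $\xi$ is free. By \eqref{normal} and \eqref{osc}, $u(\xi+r_j\nu(\xi))$ is then at least $5/8$ for even $j$ and at most $1/4$ for odd $j$. So a point of the Fatou set belongs to $X_j$ for all large even $j$, or for all large odd $j$. Thus the Fatou set is contained in the union of the sets
$$Y_J=\bigcap_{i\ge0}X_{J+2i},\qquad J\ge1.$$

\Step3 Counting. Fix $J$, and let $\CN_j$ be the least number of balls of radius $r_j$ needed to cover $Y_J$. Since $Y_J\subset\partial\Om$,
\begin{equation}\label{N1}
\CN_j\le CT^n\CN_{j-1}\qquad\text{for all }j\ge1 .
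\end{equation}
Let $j\in\{J+2,J+4,\dots\}$. Every point of $Y_J$ lies within distance $2\Lambda r_j$ of a set $F(z,r_i)$ with $i<j$ and $z\in Z_i$. For a given $i$, a ball of radius $r_i$ meets at most $C$ of these neighbourhoods, because $Z_i$ is $r_i/8$-separated. Each neighbourhood is covered by $CT^{(j-i)(n-a)}$ balls of radius $r_j$. Hence, for these $j$,
\begin{equation}\label{N2}
\CN_j\le C\sum_{i<j}\CN_i\,T^{(j-i)(n-a)} .
\end{equation}

Put $d=n-a/3$, and choose $A$ so that $\CN_i\le AT^{id}$ for $i\le J$. We prove by induction that $\CN_j\le AT^{jd}$ for $j=J+2,J+4,\dots$ The induction hypothesis and \eqref{N1} give $\CN_i\le CT^{a/3}AT^{id}$ for all $i<j$. Then \eqref{N2} gives
$$\CN_j\le AT^{jd}\cdot CT^{a/3}\sum_{l\ge1}T^{-2al/3}.$$
We fix $T$, independently of $J$, so large that $CT^{a/3}\sum_{l\ge1}T^{-2al/3}\le1$. This closes the induction. Hence $\dim Y_J\le d$ for every $J$, and the theorem follows.\qed

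\noindent\textit{Remark.} For $\lambda=0$ the same proof applies in the half-space, which for $N=2$ is the setting of \cite{Wo,LMW}. The sets $F_j$ are then closed instead of compact, the comparison principle replaces Proposition \ref{thin}, and Step 3 is applied to bounded parts of $Y_J$.\medskip

\noindent\textit{Final remark.} Two questions are left open. First, Theorem \ref{critical} does not decide the case $\beta_q=\beta(K)$. Already for $p=2$ both behaviours occur there, and Theorem \ref{main} shows that for $p\ne2$ and $q>q_c$ an exact criterion cannot be given by a Bessel capacity. Second, for $q>q_c$ let $d_-(q)$ be the infimum of the dimensions of non-removable sets, and $d_+(q)$ the supremum of the dimensions of removable sets. These numbers both equal $d_q$ when $p=2$, and we have proved that $d_-(q)<d_q<d_+(q)$ when $p\ne2$. Our method does not give their values, nor the least possible dimension of a Fatou set.

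\end{document}
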